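\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Stab}{\mathrm{Stab}}

\title{On stable fields and the Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that every stable field has trivial Brauer group and projective absolute Galois group. No assumption is made on weight, rank or largeness. We deduce that every stable division ring is commutative.
\end{abstract}

\section{Introduction}

The stable fields conjecture predicts that an infinite field with stable theory is separably closed. Macintyre \cite{ma} proved this for $\omega$-stable fields, and Cherlin and Shelah \cite{CS} for superstable ones. Krupi\'nski and Pillay \cite{KP} showed that ranks can be dispensed with when the generic type has weight $1$. The conjecture has since been verified for large fields \cite{JTWY} and for strongly stable fields \cite{JY}. Very recently, Conant, Freitag, Terry and Ye \cite{CFTY} proved it in positive characteristic, using the Frobenius map. In characteristic $0$, each of these results needs a hypothesis beyond stability, and even the instability of $\mathbb{C}(t)$ was established only this year \cite{CFTY,DF}.

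There is a companion problem for division rings.

\begin{conjecture}\label{conj}
Every stable division ring is commutative.
\end{conjecture}

This is known for superstable division rings \cite{ch,CS}, and the analogous statement holds for supersimple ones \cite{PSW}. Milliet \cite{mi} proved that a stable division ring of positive characteristic has finite dimension over its centre, so that in positive characteristic the conjecture now follows from \cite{CFTY}. In characteristic $0$, as far as we know, it was open even for quaternion algebras.

We prove Conjecture \ref{conj}. The main difficulty lies in the finite-dimensional case, which is a question about the Brauer group of a stable field.

\begin{definition}
A field $K$ has dimension at most $1$ if $\Br(E)=0$ for every algebraic extension $E$ of $K$.
\end{definition}

Our main theorem (Theorem \ref{main}) says that every stable field has dimension at most $1$. Thus its absolute Galois group has cohomological dimension at most $1$, where the stable fields conjecture predicts $0$. We do not decide that conjecture in characteristic $0$.

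The proof in \cite{KP} rests on the fact that, in weight $1$, sums of non-generic elements are non-generic. Nothing of this kind is available in general. We use instead the Steinberg relation $(u,1-u)=0$ for norm residue symbols. Let $\ell$ be a prime. Once the roots of unity have been dealt with, this relation implies that the symbol $(a,1-a^{\ell^i}b^{\ell^j})$ of degree $\ell$ vanishes whenever $i<j$. Stability then forces it to vanish in cases where there is no algebraic reason for it to do so. We turn this into an additive closure property of the radical of the symbols, and conclude that the radical is generic.

Several ideas are borrowed. The roots of unity are handled by a variant of the argument of \cite{CFTY}, with a power map and norm classes in place of the Frobenius map and power classes. Additive stabilizers which are invariant under multiplication by powers appear in \cite{JY}, and we produce one by the maximal rank argument familiar from Zilber's indecomposability theorem. The use of the equation $xa-ax=1$ comes from Milliet \cite{mi,mi2}, and the way we solve it is modelled on \cite{KSW,mi2}.

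Fields and rings may carry additional structure, and definability is with parameters. We write $K^{*n}$ for the group of $n$-th powers in $K^*$, and $\mu_n$ for the group of $n$-th roots of unity. A finite extension of a stable field is interpretable in it, hence stable. We use the following standard facts about a monster model of a stable theory; see \cite{pi,po}.

\begin{enumerate}
\item[(F1)] Given a uniformly definable family of subgroups of a definable group, every intersection of members of the family is a finite subintersection, and these intersections satisfy the descending chain condition.

\item[(F2)] An infinite definable field $K$ is additively and multiplicatively connected, with the same generic type for both groups. So a proper definable subgroup of $K^*$ has infinite index, contains no element generic over its parameters, and has finitely many additive translates with empty intersection.

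\item[(F3)] For each formula $\varphi$, the space $S_\varphi$ of global $\varphi$-types has finite Cantor--Bendixson rank, and these types are uniformly definable. In particular, let $G$ be a definable abelian group, $X\subseteq G$ a definable set and $p$ a global type in $G$. Then
$$\Stab_X(p)=\{g\in G : \forall h\in G\ \ (hx\in X)\in p \iff (hgx\in X)\in p\}$$
is a subgroup of $G$, definable uniformly in $p$, and it contains every $g$ with $gp=p$. If $p$ is a generic type of a type-definable subgroup $A$, then $\Stab_X(p)\cap A$ has finite index in $A$.
\end{enumerate}

In Section 2 we prove the main theorem. In Section 3 we deduce Conjecture \ref{conj} and state two problems.

\section{The Brauer group of a stable field}

Until Theorem \ref{main}, $\ell$ is a prime and $K$ is a stable field of characteristic $0$ containing $\mu_\ell$. We take $K$ to be a monster model.

We begin by showing that distinct linear polynomials in a generic element are multiplicatively independent in a strong sense. The proof is Fr\'echet's method of finite differences.

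\begin{lemma}\label{linear}
Let $N$ be a proper definable subgroup of $K^*$ containing $K^{*\ell}$. Let $c_1,\dots,c_n\in K$ be distinct, where $n\geq 2$, and let $\varepsilon_1,\dots,\varepsilon_n\in\{1,-1\}$ have sum $0$. If $b$ is generic over the $c_i$ and the parameters of $N$, then $\prod_i (b-c_i)^{\varepsilon_i}\notin N$.
\end{lemma}
{\em Proof.} Suppose the product lies in $N$. Write $V=K^*/N$ additively, so that $\ell V=0$. Put $k=\mathbb{Q}(c_1,\dots,c_n)$, and define $g\colon k\to V$ by $g(x)=(b-x)N$. For $\alpha\in k^*$ and $\beta\in k$, the element $(b-\beta)/\alpha$ is again generic, so it satisfies the same condition as $b$. Since $\sum\varepsilon_i=0$, this gives
$$\sum_{i=1}^n \varepsilon_i\, g(\beta+\alpha c_i)=0,$$
and the equation also holds for $\alpha=0$.

Let $m\geq n-1$ be a power of $\ell$, let $h=1/m$, and let $\nabla$ be the operator $(\nabla g)(x)=g(x+h)-g(x)$. For $i\geq 2$ put $t_i=h/(c_1-c_i)$. The translation $(\alpha,\beta)\mapsto(\alpha+t_i,\beta-t_ic_i)$ fixes $\beta+\alpha c_i$ and adds $h$ to $\beta+\alpha c_1$. Taking differences of the displayed equation along each of these $n-1$ translations kills all terms but the first, and leaves $\nabla^{n-1}g=0$. As $\ell V=0$, we get
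$$0=(\nabla^m g)(0)=g(mh)-g(0)=g(1)-g(0).$$
So $N$ contains the generic element $(b-1)/b$, contradicting (F2). \hfill $\blacksquare$\\

\begin{proposition}\label{cyclotomic}
Let $d\geq \ell$ be a power of $\ell$ such that $\mu_d\subseteq K$ and $\mu_{\ell d}\not\subseteq K$. Then the norm map from $L=K(\mu_{\ell d})$ to $K$ is surjective.
\end{proposition}
{\em Proof.} The extension $L/K$ is cyclic of degree $\ell$, so its norm group $N\leq K^*$ is definable and contains $K^{*\ell}$. Suppose $N\neq K^*$.

The group $\mathrm{Gal}(L/K)$ acts freely on $\mu_{\ell d}\setminus\mu_d$. Hence, for $x\in K$ not a root of unity,
$$\frac{1-x^{\ell d}}{1-x^d}=\prod_{\xi\in\mu_{\ell d}\setminus\mu_d}(1-\xi x)\in N.$$
Let $X$ be the set of pairs $(x,y)\in K^*\times K^*$ such that $x^d\ne 1$, $y^d\neq 1$ and $(1-x^d)N=(1-y^d)N$. By induction on $j$,
\begin{equation}\label{inv}
(x,x^{\ell^j})\in X\quad\mbox{for all $j\geq 0$ and all $x\in K^*$ of infinite order.}
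\end{equation}

Let $p_j$ be the global type of $(b,b^{\ell^j})$ for $b$ generic. It contains the formula defining $X$. Put
$$G_j=\Stab_X(p_j)\leq K^*\times K^*,\qquad W_j=\{y\in K^*:(1,y)\in G_j\}.$$
By (F3), the groups $G_j$ are uniformly definable, and $G_j$ contains $(w,w^{\ell^j})$ for every $w\in K^*$.\\[2mm]
{\bf Claim} $W_j\subseteq\mu_d$.\\[2mm]
{\em Proof of Claim.} Let $y\in W_j$. Then $(1,y^{\ell^j})\in G_j$, so $(b,(yb)^{\ell^j})\in X$ for $b$ generic over $y$ and the parameters of $N$. Together with (\ref{inv}) for $x=yb$, this shows that $N$ contains
$$\frac{1-(yb)^d}{1-b^d}=y^d\prod_{\eta\in\mu_d}\frac{b-\eta/y}{b-\eta}.$$
Also $y^d\in N$. If $y\notin\mu_d$, then the $2d$ elements $\eta$ and $\eta/y$ are distinct, contradicting Lemma \ref{linear}. \hfill $\square$\\

The projection of $G_j$ to the second coordinate is $K^{*\ell^j}W_j$. By the Claim, the $d$-th powers of the elements of this projection form the group $K^{*d\ell^j}$. So these groups are uniformly definable, and by (F1) there is $n$ with $K^{*n}=K^{*n\ell}$. Every element of $K^*$ is then the product of an $n$-th root of unity and an $\ell$-th power. Thus $K^{*\ell}$, and with it $N$, has finite index in $K^*$. This contradicts (F2). \hfill $\blacksquare$\\

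For $s\geq 1$ put $K_s=K(\mu_{\ell^s})$, so that $K_1=K$, and let $K_\infty=\bigcup_s K_s$.

\begin{corollary}\label{injective}
For every $s$, the map $\Br(K_s)\to\Br(K_\infty)$ is injective.
\end{corollary}
{\em Proof.} The extension $K_{t+1}/K_t$ is cyclic, so the kernel of $\Br(K_t)\to\Br(K_{t+1})$ is isomorphic to $K_t^*$ modulo norms. If $K_{t+1}\neq K_t$, this group is trivial by Proposition \ref{cyclotomic} applied to $K_t$. A class split by $K_\infty$ is split by some $K_t$. \hfill $\blacksquare$\\

Choose primitive $\ell^s$-th roots of unity $\zeta_s$ with $\zeta_{s+1}^\ell=\zeta_s$. For $x,y\in K^*$, let $(x,y)_s\in\Br(K_\infty)$ be the class of the algebra with generators $U,V$ and relations $U^{\ell^s}=x$, $V^{\ell^s}=y$, $UV=\zeta_sVU$. We write Brauer groups additively. Recall (see \cite{GS} and \cite[Ch.~XIV]{lf}) that these symbols are bimultiplicative and skew-symmetric, and that
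$$\ell^s(x,y)_s=0,\qquad \ell\,(x,y)_{s+1}=(x,y)_s,\qquad (x,1-x)_s=0\ \ (x\neq 1).$$
By Corollary \ref{injective}, $(x,y)_s=0$ if and only if the algebra already splits over $K_s$. This happens if and only if $y$ is a norm from $K_s[T]/(T^{\ell^s}-x)$ to $K_s$. So, for each $s$, {\em the relation $(x,y)_s=0$ is definable in $K$}. We name the elements of a small model over which all these relations are defined.

The following radicals are analogues of Kaplansky's radical in the theory of quadratic forms.

\begin{definition}
Put
$$R_s=\{x\in K^*:(x,y)_s=0\mbox{ for all }y\in K^*\},\qquad R=\bigcap_s R_s,\qquad A=\bigcap_s K^{*\ell^s}.$$
\end{definition}

Each $R_s$ is a definable subgroup containing $K^{*\ell^s}$. So $A\leq R$ are type-definable subgroups of $K^*$. The group $A$ is infinite, by saturation. It is also $\ell$-divisible: an element of $A$ has an $\ell$-th root in each $K^{*\ell^s}$, and it has only finitely many $\ell$-th roots. We fix a global generic type $q$ of $A$. It is not algebraic and does not fork over $\emptyset$.

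\begin{remark}\label{absorb}
If $H$ is a definable subgroup of $K^*$ and $H\cap A$ has finite index in $A$, then $K^{*m}\leq H$ for some power $m$ of $\ell$.
\end{remark}
{\em Proof.} Finitely many cosets of $H$ cover $A$. By compactness they cover some $K^{*m}$ with $m$ a power of $\ell$. This group is connected, being a definable homomorphic image of $K^*$. \hfill $\blacksquare$\\

\begin{lemma}\label{steinberg}
Let $r\in R$ and $u\in K^*$, let $m$ be a power of $\ell$, and suppose $ru^m\neq 1$. Then $(u,1-ru^m)_s=0$ for all $s$.
\end{lemma}
{\em Proof.} Write $m=\ell^j$ and $w=1-ru^m$. Since $(r,w)_{s+j}=0$, we have
$$(u,w)_s=m\,(u,w)_{s+j}=(u^m,w)_{s+j}=(ru^m,w)_{s+j}=0.\eqno{\blacksquare}$$

The next lemma is the heart of the proof.

\begin{lemma}\label{key}
If $r\in R$ and $z$ realizes $q|r$, then $r-z\in R$.
\end{lemma}
{\em Proof.} Since $r-z=r(1-r^{-1}z)$, after replacing $r$ by $r^{-1}$ it suffices to show that $1-rz\in R_s$ for every $s$. Fix $s$, and let $a$ be generic in $K$ over $r,z$. By symmetry of forking, $z$ realizes $q|ra$. Consider the set
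$$X=\{x\in K^*: rx\neq 1\mbox{ and }(a,1-rx)_s=0\},$$
which is definable over $r,a$. By (F3) and Remark \ref{absorb}, there is a power $m$ of $\ell$ with $K^{*m}\leq\Stab_X(q)$. In particular $a^m\in\Stab_X(q)$, so
\begin{equation}\label{shift}
z\in X\iff a^mz\in X.
\end{equation}

Choose $z'\in A$ with $(z')^m=z$. We have $ra^mz\neq 1$, since $z$ is not algebraic over $r,a$. Lemma \ref{steinberg}, applied with $u=az'$, gives $(az',1-ra^mz)_s=0$. As $z'\in R$, it follows that $(a,1-ra^mz)_s=0$. So $a^mz\in X$, and $z\in X$ by (\ref{shift}).

Thus the subgroup $\{y\in K^*:(y,1-rz)_s=0\}$, which is definable over $r,z$, contains the generic element $a$. By (F2) it is all of $K^*$. Hence $1-rz\in R_s$. \hfill $\blacksquare$\\

\begin{proposition}\label{norms}
The norm map of every cyclic extension of $K$ of degree $\ell$ is surjective.
\end{proposition}
{\em Proof.} By Kummer theory and the description of the relation $(x,y)_1=0$ given above, we have to show that $R_1=K^*$.

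Let $\varphi(x;y,y')$ be the formula $yx+y'\in R_1$. The affine group of $K$ acts on $S_\varphi$ by homeomorphisms, so it preserves Cantor--Bendixson rank. Let $\Sigma\subseteq S_\varphi$ be the set of $\varphi$-types consistent with the partial type $x\in R$. It is closed and non-empty. Let $\Sigma_0$ be the set of those members of $\Sigma$ whose rank in $S_\varphi$ is as large as possible. Then $\Sigma_0$ is finite and non-empty. Fix $\rho\in\Sigma_0$, and let
$$S=\{c\in K:\rho+c=\rho\}.$$
This is a subgroup of $(K,+)$.\\[2mm]
{\bf Claim} (i) $S\neq\{0\}$.\\
(ii) $S$ is an ideal of $K$.\\[2mm]
{\em Proof of Claim.} (i) Extend $\rho$ to a complete global type $\rho'$ containing $x\in R$, and choose a small model $M$ over which $\rho'$ does not fork. Let $z$ realize $q|M$. If $r$ realizes $\rho'|Mz$, then $z$ realizes $q|Mr$ by symmetry, and so $r-z\in R$ by Lemma \ref{key}. Hence $\rho-z\in\Sigma$. It has the same rank as $\rho$, so $\rho-z\in\Sigma_0$. There are infinitely many choices of $z$, while $\Sigma_0$ is finite. So $\rho-z=\rho-z'$ for some $z\neq z'$, and $z-z'\in S$.\\
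(ii) The group $H=\{c\in K^*:c\rho=\rho\}$ is definable, because $\rho$ is. Since $A\leq R$, multiplication by elements of $A$ permutes $\Sigma_0$. So $H\cap A$ has finite index in $A$, and by Remark \ref{absorb}, $H$ contains some $K^{*m}$. Therefore $S$ is closed under multiplication by $m$-th powers. Now the $(m-1)$-st finite difference of the polynomial $x^m$ is $m!\,x$ plus an integer. As $K$ has characteristic $0$, every element of $K$ is thus a $\mathbb{Z}$-linear combination of $m$-th powers, and (ii) follows. \hfill $\square$\\

So $S=K$. The type $\rho$ contains the formula $x\in R_1$, hence all of its additive translates. Thus any finitely many additive translates of $R_1$ intersect, and $R_1=K^*$ by (F2). \hfill $\blacksquare$\\

The conclusion of Proposition \ref{norms} is first order. So it holds for every stable field of characteristic $0$ containing $\mu_\ell$, whether saturated or not. We now drop the standing assumptions and prove the main result.

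\begin{theorem}\label{main}
Every stable field has dimension at most $1$. In particular, its Brauer group is trivial.
\end{theorem}
{\em Proof.} Let $K$ be stable. It is enough to show that $\Br(E)=0$ for every finite extension $E$ of $K$. For finite $K$ this is Wedderburn's theorem. If $K$ is infinite of positive characteristic, then it is separably closed by \cite[Theorem 1.1]{CFTY}, and the conclusion is clear.

So let $K$ have characteristic $0$, and suppose that $\alpha\in\Br(E)$ has prime order $\ell$. Choose a finite Galois extension $L/E$ which splits $\alpha$ and contains $\mu_\ell$. Let $E_0$ be the fixed field of a Sylow $\ell$-subgroup of $\mathrm{Gal}(L/E)$. Since $[E_0:E]$ is prime to $\ell$, the class $\alpha$ remains non-zero over $E_0$. Since $[E_0(\mu_\ell):E_0]$ divides both $\ell-1$ and a power of $\ell$, we have $\mu_\ell\subseteq E_0$.

There is a tower $E_0\subset E_1\subset\dots\subset E_n=L$ of cyclic extensions of degree $\ell$. Each $E_i$ is stable, so the norm from $E_{i+1}$ to $E_i$ is surjective by Proposition \ref{norms}. Hence each map $\Br(E_i)\to\Br(E_{i+1})$ is injective. So $\alpha$ is not split by $L$, a contradiction. \hfill $\blacksquare$\\

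The classical theory of fields of dimension at most $1$ now applies; see \cite[I.5.9, II.3.1]{gc}, and \cite[III.2.3, III.2.4]{gc} for the theorems of Steinberg and Springer used in (iii).

\begin{corollary}
Let $K$ be a stable field. Then:\\
(i) the absolute Galois group of $K$ is projective,\\
(ii) the norm map of every finite Galois extension of $K$ is surjective,\\
(iii) if $K$ has characteristic $0$, then every homogeneous space of a connected linear algebraic group over $K$ has a $K$-point. In particular, every quadratic form over $K$ in at least three variables is isotropic.
\end{corollary}

\section{Stable division rings}

Theorem \ref{main} shows that a stable division ring of finite dimension over its centre is commutative. To complete the proof of Conjecture \ref{conj} we need two lemmas, both consequences of (F1). Throughout this section, $D$ is a stable division ring, $Z$ is its centre, and $C(a)$ is the centralizer of $a$ in $D$.

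\begin{lemma}\label{weyl}
If $a\in D$ is transcendental over $Z$, then $xa-ax=1$ for some $x\in D$.
\end{lemma}
{\em Proof.} Let $P=D^{op}[T]$, with $T$ a central variable. Make $D$ a left $P$-module by letting $T$ act as left multiplication by $a$, and $D^{op}$ act by right multiplication. For $b\in D$ put
$$I_b=(T-b)D=\{ay-yb:y\in D\}.$$
These additive subgroups are uniformly definable. By (F1), there are conjugates $b_1,\dots,b_n$ of $a$ such that $I_{b_1}\cap\dots\cap I_{b_n}\subseteq I_b$ for every conjugate $b$ of $a$. Each right ideal $(T-b)P$ has codimension $1$ in the right $D^{op}$-vector space $P$. So there is a non-zero $f\in\bigcap_i(T-b_i)P$, and then $fD\subseteq I_b$ for every conjugate $b$ of $a$.

Let $J$ be the intersection of the right ideals $(T-b)P$ over all conjugates $b$ of $a$. If $J\neq 0$, then its unique monic element $g$ of least degree is fixed under conjugation by the non-zero elements of $D^{op}$, so $g\in Z[T]$. Since $g\in(T-a)P$, we get $g(a)=0$, which is impossible. Hence $J=0$.

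So $f\notin(T-b)P$ for some $b=c^{-1}ac$. Then $fP+(T-b)P=P$, and $D=fD+I_b=I_b$. As $I_b=I_ac$, we conclude that $I_a=D$. In particular $-1\in I_a$. \hfill $\blacksquare$\\

\begin{lemma}\label{shear}
Suppose that $D$ has characteristic $0$, that $xa-ax=1$, and that $C(a)$ is commutative. Then there is a non-zero $f\in C(a)$ with $f^{-1}xf=x+a$.
\end{lemma}
{\em Proof.} Put $F=C(a)$ and $\partial y=xy-yx$. Since $\partial a=1$ is central, $\partial$ restricts to a derivation of the field $F$. So
$$G=\{f^{-1}\partial f:f\in F^*\}$$
is a definable subgroup of $(F,+)$. It contains $(a-c)^{-1}$ for every $c\in\mathbb{Q}$.

The subgroups $yG$, for $y\in F$, are uniformly definable. For each integer $k\geq 1$, the chain $G\supseteq kG\supseteq k^2G\supseteq\dots$ stabilizes by (F1), so $kG=G$. Thus $G$ is a $\mathbb{Q}$-vector space. By (F1) again, there is $n\geq 1$ with
$$\bigcap_{0\leq i<n}a^{-i}G=\bigcap_{i\geq 0}a^{-i}G.$$
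Let $Q=(a-1)(a-2)\cdots(a-n)$. By partial fractions, $a^iQ^{-1}\in G$ for $0\leq i<n$. Hence $a^iQ^{-1}\in G$ for all $i\geq 0$, and so $a=(aQ)Q^{-1}\in G$. If $f^{-1}\partial f=a$, then $f^{-1}xf=x+a$. \hfill $\blacksquare$\\

\begin{theorem}\label{commutative}
Every stable division ring is commutative.
\end{theorem}
{\em Proof.} Suppose $D$ is a counterexample. By (F1), there is a minimal non-commutative division subring among the centralizers of subsets of $D$. Replacing $D$ by it, we may assume that $C(y)$ is commutative for every $y\notin Z$. Fix $a\notin Z$.\\[2mm]
{\bf CASE 1} $a$ is algebraic over $Z$.

By the centralizer theorem \cite[\S 15]{lam}, $D$ has finite dimension over $C(a)$, and the centralizer of $C(a)$ is $Z(a)$. As $C(a)$ is commutative, $C(a)=Z(a)$. So $D$ is a finite-dimensional central division algebra over the stable field $Z$. By Theorem \ref{main}, $D=Z$, a contradiction.\\[2mm]
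{\bf CASE 2} $a$ is transcendental over $Z$.

Then $C(a^n)$ is commutative for every $n\geq 1$. By Lemma \ref{weyl}, there is $x$ with $xa-ax=1$. If $D$ has characteristic $p>0$, then $xa^p-a^px=pa^{p-1}=0$. So $C(a^p)$ contains both $x$ and $a$, a contradiction.

Suppose $D$ has characteristic $0$. We have $x\notin Z$, so $C(x)$ is commutative, and $(-a)x-x(-a)=1$. Applying Lemma \ref{shear} to both relations, we obtain inner automorphisms $\sigma,\tau$ of $D$ with
$$\sigma(a)=a,\quad \sigma(x)=x+a,\qquad \tau(a)=a-x,\quad \tau(x)=x.$$
Then $\sigma\tau\sigma$ sends $a$ to $-x$ and $x$ to $a$, so its square sends $a$ to $-a$. Hence some $g\in D^*$ satisfies $g^{-1}ag=-a$. Now $g$ and $a$ lie in $C(a^2)$ and do not commute, a contradiction. \hfill $\blacksquare$\\

We end with two questions left open by our method. The first lies between Theorem \ref{main} and the stable fields conjecture, since $C_1$ fields have dimension at most $1$.

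\begin{problem}
Is every stable field of characteristic $0$ a $C_1$ field?
\end{problem}

The second would give a common extension of Theorem \ref{main} and of the result of \cite{PSW} on supersimple fields. Lemma \ref{steinberg} is purely algebraic, but the rest of our argument depends on definability of types.

\begin{problem}
Does every field of characteristic $0$ with simple theory have dimension at most $1$?
\end{problem}

\end{document}
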